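\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fr}{\mathfrak{r}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\wf}{\mathrm{WF}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Wave Front Sets of Tempered Representations]{Wave Front Sets of Tempered Representations: the $p$-adic Case}
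\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every generalized Whittaker module of a tempered representation of a $p$-adic reductive group is unitary and tempered for the reductive centralizer of the nilpotent orbit. It follows, for all reductive groups, that the maximal orbits in the wave front set of a tempered representation are $F$-distinguished, as conjectured by C. M\oe glin and J.-L. Waldspurger. For classical groups we show that the leading coefficients of the character count chains of Gan-Gross-Prasad descents, which proves the wave front set conjecture of D. Jiang, D. Liu and L. Zhang over $p$-adic fields. We also show that the theorem of D. Gourevitch and E. Sayag on the annihilator varieties of distinguished representations fails for geometric wave front sets over every $p$-adic field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

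Let $F$ be a $p$-adic local field of characteristic zero. The Ginzburg-Rallis model \cite{GR} of a representation $\pi$ of $\GL_6(F)$ is formed in two steps. One takes the twisted Jacquet module of $\pi$ attached to the nilpotent orbit $[3^2]$, which is a representation of $\GL_2(F)$, and then maps this module to a character. The Bessel and Fourier-Jacobi models of \cite{GGP}, and seven of the ten models of C. Wan and L. Zhang \cite{WZ}, arise in a similar way from other orbits.

The uniqueness of these models is now well understood. For the Ginzburg-Rallis model it is due to C. Nien \cite{Ni}, to D. Jiang, B. Sun and C. Zhu \cite{JSZ}, and to D. Jiang, Z. Li and G. Xi \cite{JLX}. For its analogues see \cite{Ge, GMZ}. The $p$-adic argument of \cite{JLX} rests on the fact that the distributions attached to $\pi$ have nilpotent wave front sets \cite{AGS}. This paper is about the corresponding existence problem: which nilpotent orbits support a model of a given $\pi$, and what is the dimension of that model?

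Let $\bG$ be a connected reductive group over $F$, with Lie algebra $\Fg$. Let $G$ be $\bG(F)$ or a finite central extension of it. To an $\mathfrak{sl}_2$-triple $\gamma=(e,h,f)$ in $\Fg$ and a smooth representation $\pi$ of $G$ one attaches the \emph{generalized Whittaker module} $\pi_\gamma$ (see Section \ref{ssec-GW}). It is a smooth representation of a finite cover $\widetilde M$ of $\bM(F)$, where $\bM$ is the centralizer of $\gamma$. Its dimension depends only on the $G$-orbit $\CO$ of $f$, and we also write it as $\pi_\CO$. For irreducible $\pi$, let $\wf(\pi)^{\max}$ be the set of orbits that are maximal among those with $\pi_\CO\neq0$. By a theorem of M\oe glin and Waldspurger (Theorem \ref{MW} below), these are the maximal orbits in the local expansion of the character of $\pi$, and their coefficients are $c_\CO(\pi)=\dim\pi_\CO$.

In general $\pi_\gamma$ is not admissible, and it has non-tempered quotients even when $\pi$ is supercuspidal. Our first result says that it is nevertheless controlled by its tempered quotients. We write $\Pi_t(G)$ for the set of classes of irreducible tempered representations of $G$. Dimensions are taken in $\mathbb{Z}_{\geq0}\cup\{\infty\}$, with $0\cdot\infty=0$.

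\begin{thm}[Tempered Descent]\label{thm:descent}
Let $\pi\in\Pi_t(G)$, and let $\gamma$ be any $\mathfrak{sl}_2$-triple in $\Fg$. Let $G'\subset\widetilde M$ be the preimage of the $F$-points of a connected reductive subgroup of $\bM$, with Lie algebra $\Fg'$.
\begin{itemize}
\item[(1)] The module $\pi_\gamma$ has a positive definite $\widetilde M$-invariant inner product, and its completion is a tempered representation of $G'$.
\item[(2)] For every $\mathfrak{sl}_2$-triple $\gamma'$ in $\Fg'$,
\[
\dim(\pi_\gamma)_{\gamma'}=\sum_{\sigma\in\Pi_t(G')}\dim\Hom_{G'}(\pi_\gamma,\sigma)\cdot\dim\sigma_{\gamma'}.
\]
\end{itemize}
\end{thm}

There is no assumption on $p$, on the type of $\bG$, or on the orbit. Call $\CO$ \emph{$F$-distinguished} if every $F$-split torus of $\bM$ is central in $\bG$. M\oe glin and Waldspurger conjectured that the maximal orbits of a tempered representation have this property (see the introduction of \cite{Ha}). M\oe glin \cite{Mo} proved this for classical groups, and B. Harris \cite{Ha} proved the real analogue. R. Gomez, D. Gourevitch and S. Sahi \cite{GGS2} proved it for supercuspidal representations of all reductive groups. We prove it in general.

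\begin{thm}\label{thm:dist}
If $\pi\in\Pi_t(G)$, then every orbit in $\wf(\pi)^{\max}$ is $F$-distinguished.
\end{thm}

For classical groups, Theorem \ref{thm:descent} determines the wave front set completely. Let $V$ be a non-degenerate quadratic, Hermitian or symplectic space. Let $G$ be $\mathrm{SO}(V)$, $\mathrm{U}(V)$, $\mathrm{Sp}(V)$ or $\mathrm{Mp}(V)$, with representations of the last group understood to be genuine. We say that $\CO$ has \emph{good parity} if there is an $f$-stable orthogonal decomposition
\begin{align}\label{blocks}
V=V_1\perp\cdots\perp V_k,\qquad \lambda_i=\dim V_i,\qquad \lambda_1\geq\cdots\geq\lambda_k,
\end{align}
in which $f$ has a single Jordan block on each $V_i$. This means that all the Jordan blocks of $f$ are odd in the quadratic case and even in the symplectic case. It is no condition in the Hermitian case. Every $F$-distinguished orbit has good parity, since blocks of the other parity contribute a symplectic group to $\bM$.

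Write $\gamma=\gamma_1+\cdots+\gamma_k$ according to \eqref{blocks}. Let $G_0=G$, and let $G_i$ be the classical group of $V_{i+1}\perp\cdots\perp V_k$. In the symplectic case the $G_i$ are alternately symplectic and metaplectic. For irreducible representations $\sigma_{i-1}$ of $G_{i-1}$ and $\sigma_i$ of $G_i$, the number
\[
m(\sigma_{i-1},\sigma_i):=\dim\Hom_{G_i}\big((\sigma_{i-1})_{\gamma_i},\sigma_i\big)
\]
is a Bessel multiplicity if $\lambda_i$ is odd and a Fourier-Jacobi multiplicity if $\lambda_i$ is even. (In the Hermitian Fourier-Jacobi case one fixes a splitting of the metaplectic cover, as usual.) This number is at most one \cite{AGRS, GGP, Su, W3}. For tempered representations, the local Gan-Gross-Prasad conjecture decides whether it is one, by root number conditions on the two enhanced $L$-parameters. That conjecture is a theorem of Waldspurger \cite{W2}, R. Beuzart-Plessis \cite{BP}, W. T. Gan and A. Ichino \cite{GI}, and H. Atobe \cite{At}.

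\begin{thm}\label{thm:chain}
Let $G$ be classical, let $\pi\in\Pi_t(G)$, and let $\CO$ have good parity. Then $\dim\pi_\CO$ is the number of chains
\[
\pi=\sigma_0,\ \sigma_1,\ \dots,\ \sigma_k,\qquad \sigma_i\in\Pi_t(G_i),\qquad m(\sigma_{i-1},\sigma_i)=1 .
\]
The set $\wf(\pi)^{\max}$ consists of the maximal orbits for which such a chain exists, and for these orbits $c_\CO(\pi)$ is the number of chains.
\end{thm}

For $\pi$ with a generic $L$-parameter, Jiang, Liu and Zhang \cite{JLZ} introduced the \emph{arithmetic wave front set} $\wf_{\mathrm{ari}}(\pi)$ by consecutive descents of parameters. In the notation above, it consists of the orbits \eqref{blocks} that admit a chain of enhanced generic $L$-parameters of $G_0,\dots,G_k$, beginning with that of $\pi$, whose consecutive terms satisfy the root number conditions. They conjectured the following equality.

\begin{cor}\label{cor:JLZ}
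Let $G$ be classical, and let $\pi$ be an irreducible representation with a generic $L$-parameter. Then $\wf_{\mathrm{ari}}(\pi)^{\max}=\wf(\pi)^{\max}$.
\end{cor}

The corollary uses the local Langlands correspondence in the same form as the works on the Gan-Gross-Prasad conjecture cited above. None of the theorems of this paper uses it. We do not treat the Archimedean case of the conjecture of \cite{JLZ}.

The spectrum of the \emph{first} descent, where $\lambda_1$ is as large as possible, was studied in \cite{JZ, CJLZ}. This does not suffice for Corollary \ref{cor:JLZ}. C.-C. Tsai \cite{Ts} showed that $\wf(\pi)^{\max}$ may contain incomparable geometric orbits, so a maximal orbit need not begin with the first descent. Theorem \ref{thm:descent} handles all descents at once.

Our last result concerns periods. Gourevitch and Sayag \cite{GS} proved that if an irreducible representation of a real reductive group is distinguished by a spherical subgroup $H$, then the dense orbit of its annihilator variety meets $\Fh^\perp$. They conjectured a $p$-adic analogue. The annihilator variety is the Zariski closure of the wave front set, and we show that over $F$ the statement for this Zariski closure is false.

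\begin{thm}\label{thm:counter}
Let $G$ be the quasi-split unitary group in eight variables attached to the unramified quadratic extension of $F$. There are a symmetric subgroup $H=\mathrm U_5\times\mathrm U_3$ and an irreducible supercuspidal representation $\pi$ of $G$ with $\Hom_H(\pi,\mathbb C)\neq0$, such that the Zariski closure of $\wf(\pi)^{\max}$ is the closure of the geometric orbit $[6,2]$. This orbit does not meet $\Fh^\perp$, even over $\overline F$.
\end{thm}

We do not exclude that a smaller geometric orbit, meeting $\Fh^\perp$, contains a rational orbit of $\pi$ that is maximal for the $p$-adic topology.

Let us explain the method. We integrate matrix coefficients over the unipotent group attached to $\gamma$. A transversality argument shows that the integral stabilizes. This makes the resulting form positive definite, and not merely semi-definite. The point at which it stabilizes grows only logarithmically with the vectors, and this yields temperedness. Stable integrals of this kind were obtained by E. Lapid and Z. Mao \cite{LM} for Whittaker models and by Y. Liu \cite{Li} for Bessel models. Our use of eigenvectors of small compact subgroups comes from F. Rodier \cite{Ro} and from \cite{MW}. The use of a Plancherel decomposition follows \cite{SV}, and the exchange of roots follows \cite{GRS, GGS1}. The arithmetic obstruction behind Theorem \ref{thm:counter} is of the kind found by Tsai \cite{Ts}.

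The paper is organized as follows. Section \ref{sec-pre} contains the notation and the known results that we need. In Section \ref{sec-main} we deduce all the results above from four technical Propositions \ref{P1}, \ref{P2}, \ref{P3} and \ref{P4}. These are proved in Sections \ref{sec-P1}, \ref{sec-P2}, \ref{sec-P3} and \ref{sec-P4}, respectively.

\section{Generalized Whittaker Models and Wave Front Sets}\label{sec-pre}

Let $\mathfrak o$ be the ring of integers of $F$, and $\varpi$ a uniformizer. Let $\psi$ be a character of $F$ that is trivial on $\mathfrak o$ but not on $\varpi^{-1}\mathfrak o$. Let $\kappa$ be the trace form of a faithful representation of $\bG$. It is non-degenerate on the Lie algebra of every reductive subgroup. A smooth representation is called \emph{unitary} if it is given with an invariant positive definite Hermitian form. It need not be admissible.

If $G$ is an extension of $\bG(F)$ of degree $n$, we define $\exp X\in G$ to be the $n$-th power of any lift of $\exp(X/n)$. This map commutes with conjugation. It gives the canonical splitting over unipotent subgroups, and it satisfies the Campbell-Hausdorff formula near $0$. With this convention, covers need no separate treatment.

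\subsection{Eigenvectors of small subgroups}
Fix $\gamma=(e,h,f)$, and let $\Fg=\bigoplus_j\Fg_j$ be the grading by $\ad\,h$, so that $f\in\Fg_{-2}$. Fix a graded lattice $\Lambda=\bigoplus_j\Lambda_j$ in $\Fg$, with dual lattice $\Lambda^*$ for $\kappa$. There is an integer $c_0$ such that for $r,r'\geq c_0$ the following hold:
\begin{itemize}
\item $K_r:=\exp(\varpi^r\Lambda)$ is a compact open subgroup of $G$, normal in $K_{c_0}$;
\item $\log(\exp X\exp X')\in X+X'+\varpi^{r+r'-c_0}\Lambda$ for $X\in\varpi^r\Lambda$ and $X'\in\varpi^{r'}\Lambda$;
\item $K_r=\exp(\varpi^r\Lambda_{\geq2})\exp(\varpi^r\Lambda_{\leq1})$.
\end{itemize}
For $Y\in\Fg$ we write $\chi_Y(\exp X)=\psi(\kappa(Y,X))$. If $Y\in\varpi^{c_0-2r}\Lambda^*$, this is a character of $K_r$, and we denote its eigenspace in $\pi$ by $\pi[r,Y]$.

\begin{lem}\label{orth}
For every compact $\Omega\subset G$ there is an integer $c(\Omega)$ with the following property. If $\pi$ is unitary, $w,w'\in\pi[r,Y]$, $g\in\Omega$ and $\la\pi(g)w,w'\ra\neq0$, then
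\[
\Ad(g)Y-Y\in\varpi^{-r-c(\Omega)}\Lambda^*.
\]
\end{lem}

\begin{proof}
Choose $c(\Omega)\geq0$ with $\varpi^{c(\Omega)}\Lambda\subset\Ad(g)\Lambda$ for all $g\in\Omega$. Then $\pi(g)w$ and $w'$ are eigenvectors of $K_{r+c(\Omega)}$, with characters $\chi_{\Ad(g)Y}$ and $\chi_Y$. These characters must agree.
\end{proof}

\subsection{Generalized Whittaker modules}\label{ssec-GW}
Let $Y\in\Fg$. By a \emph{Heisenberg pair} for $Y$ we mean the Lie algebra $\Fr$ of a unipotent subgroup, together with a subspace $\Fc$, such that:
\begin{itemize}
\item $[\Fr,\Fr]\subset\Fc\subset\Fr$ and $\kappa(Y,[\Fr,\Fc])=0$;
\item the form $\kappa(Y,[\cdot,\cdot])$ is non-degenerate on $\Fr/\Fc$.
\end{itemize}
Then $\chi_Y$ is a character of $\exp\Fc$. There is a unique irreducible smooth representation $\CS$ of $\exp\Fr$ on which $\exp\Fc$ acts by $\chi_Y$. By the Stone-von Neumann theorem, the twisted coinvariants of a smooth representation $\pi$ factor as
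\begin{align}\label{factor}
\pi_{\exp\Fc,\chi_Y}=\pi(\Fr,\Fc)\otimes\CS,\qquad \pi(\Fr,\Fc):=\Hom_{\exp\Fr}(\CS,\pi_{\exp\Fc,\chi_Y}).
\end{align}
The functor $\pi\mapsto\pi(\Fr,\Fc)$ is exact.

\begin{lem}[Exchange of Roots]\label{exchange}
Let $\Fc\subset\Fc'\subset\Fr'\subset\Fr$, where $\Fc'/\Fc$ is isotropic and $\Fr'/\Fc$ is its orthogonal space. Then $(\Fr',\Fc')$ is a Heisenberg pair for $Y$, and $\pi(\Fr',\Fc')\cong\pi(\Fr,\Fc)$.
\end{lem}

\begin{proof}
The coinvariants $\CS_{\exp\Fc',\chi_Y}$ form the irreducible representation attached to $(\Fr',\Fc')$, as one sees in a Schr\"odinger model. Now take coinvariants in \eqref{factor}.
\end{proof}

The pair $(\Fg_{\geq1},\Fg_{\geq2})$ is a Heisenberg pair for $f$. We put
\[
N=\exp\Fg_{\geq1},\qquad U=\exp\Fg_{\geq2},\qquad \chi=\chi_f|_U,\qquad \pi_\gamma=\pi(\Fg_{\geq1},\Fg_{\geq2}).
\]
Let $P=LN$ be the parabolic subgroup of $\bG(F)$ with Lie algebra $\Fg_{\geq0}$, where $L$ has Lie algebra $\Fg_0$. Let $M\subset G$ be the preimage of $\bM(F)\subset L$. Let $\widetilde M$ be the pullback to $M$ of the metaplectic cover of $\mathrm{Sp}(\Fg_1)$. It acts on $\CS$ by the Weil representation, hence smoothly on $\pi_\gamma$, and $\pi_{U,\chi}=\pi_\gamma\otimes\CS$ as $\widetilde M$-modules. Elements of $\bM(F)$ preserve the non-degenerate form $\kappa(\cdot,\ad(f)^j\cdot)$ on $\Fg_j$ for each $j\geq1$. So they preserve the Haar measures of $U$ and $N$.

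The following theorem is proved in \cite{MW} for odd $p$, in \cite{Va} for $p=2$, and in \cite{PP} for covers. Orbits are ordered by closure in the $p$-adic topology.

\begin{thm}\label{MW}
Let $\pi$ be irreducible, and let $\sum_\CO c_\CO(\pi)\widehat\mu_\CO$ be the Harish-Chandra--Howe expansion of its character near the identity, normalized as in \cite{MW}. The sets $\{\CO: c_\CO(\pi)\neq0\}$ and $\{\CO:\pi_\CO\neq0\}$ have the same maximal elements, and $\dim\pi_\CO=c_\CO(\pi)<\infty$ for each of them.
\end{thm}

\subsection{Tempered representations}\label{ssec-temp}
A unitary representation on a Hilbert space is \emph{tempered} if it is weakly contained in the regular representation. Let $\Xi^G\leq1$ be Harish-Chandra's function, and let $\varsigma\geq1$ be a logarithmic height function. Both are pulled back from $\bG(F)$. We use the following standard facts.
\begin{itemize}
\item[(T1)] The matrix coefficients of smooth vectors in a tempered representation are $O(\Xi^G)$ \cite[Theorem 2]{CHH}. Since $\Xi^G$ is itself such a coefficient, and temperedness passes to closed subgroups, $\Xi^G|_{G'}\ll\Xi^{G'}$ for every connected reductive subgroup $G'$.
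\item[(T2)] A unitary representation is tempered if, on a dense subspace, its matrix coefficients are $O(\Xi^G\varsigma^d)$ for some $d$. Indeed, these coefficients lie in $L^{2+\epsilon}$ of the common kernel $G^1$ of the unramified characters, for every $\epsilon>0$. So the restriction to $G^1$ is tempered \cite[Theorem 1]{CHH}, and $G/G^1$ is abelian.
\item[(T3)] There is $d$ such that $\int_N\Xi^G(nl)\varsigma(nl)^{-d}\,dn\ll\delta_P(l)^{1/2}\Xi^L(l)$ for $l\in L$ \cite[Proposition II.4.5]{W1}.
\item[(T4)] If $\nu$ is a non-central $F$-cocharacter of $\bG$, then $\Xi^G(\nu(\varpi)^k)$ decays exponentially as $k\to\pm\infty$ \cite[Lemme II.1.1]{W1}.
\end{itemize}

\section{Proof of the Main Theorems}\label{sec-main}

\subsection{Four propositions}
Let $a\in G$ lie above the value at $\varpi^{-1}$ of the cocharacter defined by $h$. Thus $\Ad(a)$ is multiplication by $\varpi^{-j}$ on $\Fg_j$. Put
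\[
U_0=K_{c_0}\cap U,\qquad U_t=a^tU_0a^{-t}\quad(t\geq0).
\]
These compact open subgroups increase with $t$, and their union is $U$.

\begin{prop}\label{P1}
There is a constant $C$, depending only on $G$, $\gamma$ and $\Lambda$, with the following property. If $\pi$ is a smooth unitary representation and $v,v'\in\pi$ are fixed by $K_c$, where $c\geq c_0$, then
\[
B(v,v'):=\int_{U_t}\la\pi(u)v,v'\ra\overline{\chi(u)}\,du
\]
is independent of $t\geq c+C$. The form $B$ descends to a positive definite $MN$-invariant Hermitian form on $\pi_{U,\chi}$.
\end{prop}

By Schur's lemma for $\CS$, we have
\[
B(x\otimes\varphi,x'\otimes\varphi')=B_\gamma(x,x')\la\varphi,\varphi'\ra
\]
for a positive definite $\widetilde M$-invariant form $B_\gamma$ on $\pi_\gamma$. Fix a unit vector $\varphi\in\CS$, and put
\[
s(m)=\sup_{n\in N}|\la\CS(n)\CS(m)\varphi,\varphi\ra|\leq1\qquad(m\in\widetilde M).
\]

\begin{prop}\label{P2}
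There is $d$ such that, for $\pi\in\Pi_t(G)$ and $x,x'\in\pi_\gamma$,
\[
|B_\gamma(mx,x')|\ll s(m)\,\Xi^L(m)\,\varsigma(m)^d\qquad(m\in\widetilde M).
\]
\end{prop}

\begin{prop}\label{P3}
Let $\gamma'=(e',h',f')$ be an $\mathfrak{sl}_2$-triple in $\Fm=\mathrm{Lie}(\bM)$. Assume that
\begin{align}\label{star}
\text{for every $k\geq1$, the eigenvalues of $\ad\,h'$ on $\Fg^e\cap\Fg_k$ lie in $[-k,k]$.}
\end{align}
Then $\pi_{\gamma+\gamma'}\cong(\pi_\gamma)_{\gamma'}$ as vector spaces, for every smooth representation $\pi$ of $G$.
\end{prop}

\begin{prop}\label{P4}
Let $V$ be the split Hermitian space of dimension $8$ over the unramified quadratic extension of $F$, and let $G=\mathrm U(V)$. There are an involution $\theta\in G$ of trace $2$, with centralizer $H$, and an irreducible supercuspidal representation $\pi$ of $G$, such that:
\begin{itemize}
\item[(1)] $\Hom_H(\pi,\mathbb C)\neq0$;
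\item[(2)] $\pi_\CO=0$ whenever $\CO$ has a Jordan block of size at least $7$;
\item[(3)] $\pi_\CO\neq0$ for some $\CO$ of type $[6,1,1]$.
\end{itemize}
\end{prop}

\subsection{The proof of Theorem \ref{thm:descent}}
Put $D=\pi_\gamma$, with the inner product $B_\gamma$. By Proposition \ref{P2} and (T1), its matrix coefficients on $G'$ are $O(\Xi^{G'}\varsigma^d)$. Part (1) follows from (T2).

Write the completion of $D$ as a direct integral, over a measure space $(Z,\mu)$, of irreducible unitary representations of $G'$. By (1), almost all of them are tempered. Let $\sigma_z$ denote the space of smooth vectors of the component at $z$. The space $D$ has a countable basis, and each basis vector has an open stabilizer, hence countably many translates. After discarding a null set, we therefore obtain $G'$-maps $\ell_z:D\to\sigma_z$ with
\[
B_\gamma(x,x')=\int_Z\la\ell_z(x),\ell_z(x')\ra\,d\mu(z).
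\]
Apply Proposition \ref{P1} to $(G',\gamma')$, and denote the resulting objects by $U'$, $\chi'$ and $B'$. An open subgroup that fixes $x$ also fixes every $\ell_z(x)$. So a single compact subgroup $U'_t$ computes $B'$ for all these vectors, and Fubini's theorem gives
\[
B'(x,x)=\int_ZB'(\ell_z(x),\ell_z(x))\,d\mu(z).
\]
Since $B'$ is positive definite on $D_{U',\chi'}$, the maps $D_{U',\chi'}\to(\sigma_z)_{U',\chi'}$ have no common kernel. By \eqref{factor}, neither do the maps $D_{\gamma'}\to(\sigma_z)_{\gamma'}$. This proves the inequality $\leq$ in (2).

Conversely, take finitely many distinct $\sigma_i\in\Pi_t(G')$, and $n_i$ linearly independent maps $D\to\sigma_i$ for each $i$. By Schur's lemma, the resulting map $D\to\bigoplus_i\sigma_i^{\oplus n_i}$ is onto. Exactness gives $\dim D_{\gamma'}\geq\sum_in_i\dim(\sigma_i)_{\gamma'}$, which proves the inequality $\geq$. \qed

\subsection{The proof of Theorem \ref{thm:dist}}
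Let $\CO\in\wf(\pi)^{\max}$. By Theorem \ref{MW} and Proposition \ref{P1}, $\pi_\gamma$ is a non-zero finite-dimensional unitary representation of $\widetilde M$. Hence its matrix coefficients cannot all tend to zero along a sequence in $\widetilde M$. Suppose that $\nu$ is an $F$-cocharacter of $\bM$ that is not central in $\bG$, and let $m_k\in\widetilde M$ lie above $\nu(\varpi)^k$. By Proposition \ref{P2}, we reach a contradiction once we show that $s(m_k)\Xi^L(m_k)$ decays exponentially as $k\to+\infty$ or as $k\to-\infty$.

If $\nu$ is not central in $L$, this follows from (T4). Otherwise $\nu$ acts trivially on $\Fg_0$. It fixes $e$ and $f$, and $\Fg$ is generated by $\Fg_0\oplus\Fg_1$ under $\ad\,e$ and $\ad\,f$. So $\nu$ acts non-trivially on $\Fg_1$.

Choose a $\nu$-stable polarization of $\Fg_1$ in which one Lagrangian contains all the positive weight spaces. In the corresponding Schr\"odinger model, $m_k$ acts, up to a scalar of modulus one, by the $k$-th power of a unitary dilation. The determinant of this dilation has absolute value different from $1$. Thus $\|\CS(m_k)\varphi\|_\infty$ decays exponentially in one of the two directions. The operators $\CS(n)$ preserve the supremum norm, so $s(m_k)\leq\|\CS(m_k)\varphi\|_\infty\|\varphi\|_1$. This is the required decay. \qed

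\subsection{The proofs of Theorem \ref{thm:chain} and Corollary \ref{cor:JLZ}}
Put $V'=V_2\perp\cdots\perp V_k$ and $\gamma'=\gamma_2+\cdots+\gamma_k$. We check \eqref{star} for the pair $(\gamma_1,\gamma')$. A highest weight vector of $\gamma_1$ of positive weight lies in
\[
\mathrm{End}(V_1)\oplus\Hom(V_1,V')\oplus\Hom(V',V_1).
\]
On the first summand $\ad\,h'$ is zero. On the other two the highest weight is $\lambda_1-1$, and the eigenvalues of $\ad\,h'$ are at most $\lambda_2-1\leq\lambda_1-1$ in absolute value. So \eqref{star} holds.

If $\lambda_1>1$, the Lie algebra of $G_1$ contains the derived algebra of the centralizer of $\gamma_1$. If $\lambda_1=1$, then $\gamma_1=\gamma'=0$. In either case $(\pi_{\gamma_1})_{\gamma'}$ may be computed in $G_1$. Proposition \ref{P3} and Theorem \ref{thm:descent} now give
\[
\dim\pi_\CO=\dim(\pi_{\gamma_1})_{\gamma'}=\sum_{\sigma_1\in\Pi_t(G_1)}m(\pi,\sigma_1)\dim(\sigma_1)_{\gamma'}.
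\]
(In the Hermitian Fourier-Jacobi case, the chosen splitting identifies genuine representations of the cover with representations of $G_1$. It does so by twisting with a unitary character, which changes no dimensions.) Since every multiplicity is $0$ or $1$, the first assertion of Theorem \ref{thm:chain} follows by induction on $k$. By Theorem \ref{thm:dist}, the orbits in $\wf(\pi)^{\max}$ have good parity. The second assertion then follows from Theorem \ref{MW}.

We turn to Corollary \ref{cor:JLZ}. A representation $\pi$ with a generic parameter is an irreducible standard module \cite{MW2, GI, At}:
\[
\pi=\tau_1|\det|^{s_1}\times\cdots\times\tau_l|\det|^{s_l}\rtimes\pi_0,
\]
where the $\tau_i$ and $\pi_0$ are tempered and $s_i>0$. Replace the $s_i$ by purely imaginary numbers in general position. This gives an irreducible tempered representation $\pi^t$. The representations $\pi$ and $\pi^t$ have isomorphic restrictions to a compact open subgroup, so their characters agree near the identity. Hence $\wf(\pi)^{\max}=\wf(\pi^t)^{\max}$.

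The replacement changes neither the component group of the parameter nor the character of it attached to $\pi$. It does not change the root number conditions either. Indeed, a summand $\rho$ of a parameter and its dual (or conjugate dual) enter these conditions together, and only through $\dim\rho$ and $\det\rho(-1)$, which are unaffected by unramified twists. The same replacement can be made in every term of a chain of generic parameters.

By the Gan-Gross-Prasad theorem for tempered representations, $\CO\in\wf_{\mathrm{ari}}(\pi)$ therefore holds if and only if there is a chain for $\pi^t$ as in Theorem \ref{thm:chain}. That theorem gives $\wf_{\mathrm{ari}}(\pi)^{\max}=\wf(\pi^t)^{\max}$. \qed

\subsection{The proof of Theorem \ref{thm:counter}}
Take $\theta$, $H$ and $\pi$ from Proposition \ref{P4}. The eigenspaces of $\theta$ have dimensions $5$ and $3$. By (2), every orbit in $\wf(\pi)^{\max}$ has type at most $[6,2]$. By (3), one of them has type $[6,2]$ or $[6,1,1]$.

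The second type is impossible. A block of size $6$ is a split Hermitian space, so its orthogonal complement in $V$ is a split plane. The group $\bM$ would then contain $\mathrm U(1,1)$, contrary to Theorem \ref{thm:dist}. This determines the Zariski closure.

Over $\overline F$, the space $\Fh^\perp$ consists of the elements of $\mathfrak{gl}_8$ that anticommute with $\theta$. A nilpotent element of this space has a Jordan basis of $\theta$-eigenvectors, with signs alternating along each block. If all its blocks were even, $\theta$ would have trace $0$. So $[6,2]$ does not meet $\Fh^\perp$. \qed

\section{Proof of Proposition \ref{P1}}\label{sec-P1}

The geometric input is that $\Ad(u)f\neq f$ for $u\in U\setminus\{1\}$. This holds because $\Fg^f\subset\Fg_{\leq0}$. We also note, for $c\geq c_0$ and $j\geq0$, that
\begin{align}\label{fix}
\text{if $w$ is fixed by $K_c$, then $\pi(a^{-j})w$ is fixed by $\exp(\varpi^{c+j}\Lambda_{\leq1})$.}
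\end{align}

\begin{lem}\label{shell}
Let $\Omega$ be a compact open subset of $U\setminus\{1\}$. There are integers $b$ and $t_0$ with the following property. Let $\pi$ be unitary, let $t\geq t_0$, and suppose that $\pi(a^{-t})v$ and $\pi(a^{-t})v'$ are fixed by $\exp(\varpi^{2t-b}\Lambda_{\leq1})$. Then
\[
\int_{a^t\Omega a^{-t}}\la\pi(u)v,v'\ra\overline{\chi(u)}\,du=0.
\]
\end{lem}

\begin{proof}
By compactness we can choose $b$ so that $\Ad(u)f-f\notin\varpi^{b-c(\Omega)}\Lambda^*$ for all $u\in\Omega$. Put $r=2t-b$ and $Y=\varpi^{-2t}f$. Then
\begin{align}\label{far}
\Ad(u)Y-Y\notin\varpi^{-r-c(\Omega)}\Lambda^*\qquad(u\in\Omega).
\end{align}
Choose $t_0$ so that, for $t\geq t_0$, we have $r\geq c_0$ and $Y\in\varpi^{c_0-2r}\Lambda^*$, and $\Omega$ is bi-invariant under $A=K_r\cap U$.

Let $w$ be the average of $\overline{\chi_Y(u)}\pi(ua^{-t})v$ over $u\in A$, and define $w'$ in the same way from $v'$. The set $\exp(\varpi^r\Lambda_{\leq1})$ lies in the kernel of $\chi_Y$ and fixes $\pi(a^{-t})v$, and $K_r=A\exp(\varpi^r\Lambda_{\leq1})$. So the average over $A$ equals the average over $K_r$. Hence $w\in\pi[r,Y]$, and likewise $w'\in\pi[r,Y]$.

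We have $\chi(a^tua^{-t})=\chi_Y(u)$ for $u\in U$. The integral in the lemma is therefore a multiple of
\[
\int_\Omega\la\pi(u)w,w'\ra\overline{\chi_Y(u)}\,du .
\]
The integrand vanishes identically, by \eqref{far} and Lemma \ref{orth}.
\end{proof}

Apply the lemma to $\Omega=U_1\setminus U_0$, for which $a^t\Omega a^{-t}=U_{t+1}\setminus U_t$. By \eqref{fix}, its hypothesis holds for $K_c$-fixed vectors once $t\geq\max(t_0,c+b)$. This proves the first assertion of Proposition \ref{P1}.

Let $p_t$ be the orthogonal projection of $\pi$ onto the $(U_t,\chi)$-eigenspace. For all large $t$,
\[
B(v,v)=\vol(U_t)\,\|p_tv\|^2 .
\]
A vector $v$ maps to zero in $\pi_{U,\chi}$ if and only if $p_tv=0$ for large $t$ \cite[2.33]{BZ}. Hence $B$ descends to a positive definite form on $\pi_{U,\chi}$.

It remains to prove invariance. An element $n\in N$ fixes $\chi$. It also normalizes $U_t$ for large $t$, because $a^{-t}na^t\to1$. So $B$ is $N$-invariant.

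Let $m\in M$ and put $U_0'=m^{-1}U_0m$. Since $m$ preserves $\chi$ and $du$, the number $B(\pi(m)v,\pi(m)v')$ is the limit of the integrals of $\la\pi(u)v,v'\ra\overline{\chi(u)}$ over $a^tU'_0a^{-t}$. The sets $U_0\setminus U_0'$ and $U_0'\setminus U_0$ are compact, open, and do not contain $1$. By Lemma \ref{shell} and \eqref{fix}, this limit equals $B(v,v')$. \qed

\section{Proof of Proposition \ref{P2}}\label{sec-P2}

Choose $v,v'\in\pi$ with images $x\otimes\varphi$ and $x'\otimes\varphi$ in $\pi_{U,\chi}$. For $X\in\Fg_1$ and $m\in\widetilde M$, put
\[
\Phi_m(X)=\la\CS(\exp X)\CS(m)\varphi,\varphi\ra .
\]
Then $B(\pi(\exp(X)m)v,v')=B_\gamma(mx,x')\Phi_m(X)$. By the orthogonality relations for the Heisenberg group, $\int_{\Fg_1}|\Phi_m(X)|^2dX$ is a positive constant independent of $m$. Normalizing $dX$ so that this constant is $1$, we get
\begin{align}\label{extract}
B_\gamma(mx,x')=\int_{\Fg_1}B\big(\pi(\exp(X)m)v,v'\big)\overline{\Phi_m(X)}\,dX .
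\end{align}

The vector $\varphi$ is fixed by $\exp\Lambda'$ for some lattice $\Lambda'\subset\Fg_1$. Both $\varphi$ and $\CS(m)\varphi$ are then fixed by $\exp(\Lambda'\cap\Ad(m)\Lambda')$. So $\Phi_m$ is supported in the symplectic dual of the lattice $\Lambda'\cap\Ad(m)\Lambda'$. On this support $\varsigma(\exp X)\ll\varsigma(m)$, and hence the vector $\pi(\exp(X)m)v$ is fixed by some $K_c$ with $c\ll\varsigma(m)$.

By Proposition \ref{P1}, the form $B$ in \eqref{extract} is thus given by an integral over $U_t$ with $t\ll\varsigma(m)$. On $U_t$ we have $\varsigma\ll1+t$. Using (T1) for the fixed vectors $v$ and $v'$, we obtain, for some constant $C'$,
\[
|B_\gamma(mx,x')|\ll s(m)\int_{\{n\in N\,:\,\varsigma(n)\leq C'\varsigma(m)\}}\Xi^G(nm)\,dn .
\]
On the domain of integration $\varsigma(nm)\ll\varsigma(m)$. The right side is therefore
\[
\ll s(m)\,\varsigma(m)^d\int_N\Xi^G(nm)\varsigma(nm)^{-d}\,dn .
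\]
Since $\delta_P(m)=1$, the proposition follows from (T3). \qed

\section{Proof of Proposition \ref{P3}}\label{sec-P3}

We connect the two models by a family of Heisenberg pairs for $Y=f+f'$. Write $\Fg=\Fm\oplus\Fm^\perp$, where $\Fm^\perp$ is the sum of the non-trivial isotypic components for $\gamma$. Let $\Fm_j$ be the $j$-eigenspace of $\ad\,h'$ in $\Fm$. Let $\Fm^\perp_{i,j}$ be the $(i,j)$-eigenspace of $(\ad\,h,\ad\,h')$ in $\Fm^\perp$. For a real number $0<s\leq1$, give bidegree $(i,j)$ the weight $i+sj$, and put
\[
\Fr_s=\Fm_{\geq1}\oplus\bigoplus_{i+sj\geq1}\Fm^\perp_{i,j},\qquad
\Fc_s=\Fm_{\geq2}\oplus\bigoplus_{i+sj>1}\Fm^\perp_{i,j},\qquad
E_s=\bigoplus_{i+sj=1}\Fm^\perp_{i,j}.
\]
Thus $\Fr_s/\Fc_s=\Fm_1\oplus E_s$. For $s=1$ this is the pair that defines $\pi_{\gamma+\gamma'}$.

\subsection{Each $(\Fr_s,\Fc_s)$ is a Heisenberg pair}
We have $[\Fm,\Fm^\perp]\subset\Fm^\perp$ and $\kappa(Y,[\Fm,\Fm^\perp])=0$. The second equality holds because $f$ centralizes $\Fm$ and $f'\in\Fm$. A bracket of two elements of $\Fr_s\cap\Fm^\perp$ has weights at least $2$, so its component in $\Fm$ lies in $\Fm_{\geq2}$. If one of the two elements is in $\Fc_s$, the weights are greater than $2$. The linear forms $\kappa(f,\cdot)$ and $\kappa(f',\cdot)$ are supported in weights $2$ and $2s$, respectively. It follows that $[\Fr_s,\Fr_s]\subset\Fc_s$ and $\kappa(Y,[\Fr_s,\Fc_s])=0$.

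We claim that $\kappa(f,[\cdot,\cdot])$ is non-degenerate on $E_s$. Its radical is $E_s\cap\Fg^f$. A non-zero bihomogeneous element of this space is a lowest weight vector for $\gamma$. So it has $i=-k$ with $k\geq1$, and $j=(k+1)/s>k$. Applying $\ad(e)^k$ gives a contradiction to \eqref{star}. This proves the claim.

This form pairs degree $j$ with degree $-j$. With superscripts referring to $j$, we conclude that
\begin{align}\label{balance}
\dim E_s^{j<0}=\dim E_s^{j>0}.
\end{align}
For $s<1$, the element $f'$ contributes nothing to $\kappa(Y,[\cdot,\cdot])$ on $E_s$. This form is non-degenerate on $\Fm_1$, and $\Fm_1$ is orthogonal to $E_s$. So $(\Fr_s,\Fc_s)$ is a Heisenberg pair for $s<1$. For $s=1$ it is one by the definition of $\pi_{\gamma+\gamma'}$.

\subsection{The space $\pi(\Fr_s,\Fc_s)$ is independent of $s$}
For $s'$ slightly smaller than $s$,
\[
\Fc_{s'}=\Fc_s\oplus E_s^{j<0},\qquad \Fr_{s'}=\Fc_s\oplus\Fm_1\oplus E_s^{j\leq0}.
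\]
The forms defined by $f$ and by $f'$ pair degrees $j$ with sum $0$ and $2$, respectively. Hence $E_s^{j<0}$ is orthogonal to $\Fm_1\oplus E_s^{j\leq0}$. By \eqref{balance}, the latter is its full orthogonal space. Lemma \ref{exchange} gives $\pi(\Fr_{s'},\Fc_{s'})\cong\pi(\Fr_s,\Fc_s)$.

If $s<1$ and $s'$ is slightly larger than $s$, the same argument applies with the signs of $j$ reversed, since only $f$ contributes on $E_s$. So the isomorphism class of $\pi(\Fr_s,\Fc_s)$ is locally constant on $(0,1]$, and therefore constant.

\subsection{The case of small $s$}
Let $\Fg_1^+$ and $\Fg_1^0$ be the parts of $\Fg_1$ on which $\ad\,h'$ is positive and zero, respectively. For small $s$,
\[
\Fc_s=\Fm_{\geq2}\oplus\Fg_1^+\oplus\Fg_{\geq2},\qquad
\Fr_s=\Fm_{\geq1}\oplus\Fg_1^0\oplus\Fg_1^+\oplus\Fg_{\geq2}.
\]
The coinvariants of $\pi_{U,\chi}=\pi_\gamma\otimes\CS$ under $\exp\Fg_1^+$ are $\pi_\gamma\otimes\CS_0$. Here $\CS_0$ is the irreducible representation of the Heisenberg group of $\Fg_1^0$.

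The group $\exp\Fm_{\geq1}$ acts trivially on $(\Fg_1^0\oplus\Fg_1^+)/\Fg_1^+$, so it acts on $\CS_0$ by a character. This character is invariant under the torus defined by $h'$, hence trivial. Taking the remaining coinvariants under $\exp\Fm_{\geq2}$, we find from \eqref{factor} that $\pi(\Fr_s,\Fc_s)=(\pi_\gamma)_{\gamma'}$. \qed

\section{Proof of Proposition \ref{P4}}\label{sec-P4}

The representation will be a summand of a representation compactly induced from a character $\chi_Y$. We first prove a criterion, valid for any $G$, under which such a character forces a model to exist.

\subsection{From eigenvectors to models}

\begin{lem}\label{packet}
Let $\Gamma\in f+\Fg_{\geq-1}$, and let $c$ be an integer with $\Gamma\in\varpi^{c_0-2c}\Lambda^*$. For all sufficiently large $t$, every unitary representation $\pi$ with $\pi[t+c,\varpi^{-2t}\Gamma]\neq0$ satisfies $\pi_\gamma\neq0$.
\end{lem}

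\begin{proof}
Put $r=t+c$ and $Y=\varpi^{-2t}\Gamma$. Below, $O(1)$ denotes integers bounded independently of $t$. The map $\ad\,\Gamma$ is injective on $\Fg_{\geq2}$, because its term of lowest degree is $\ad f$. This has two consequences.
\begin{itemize}
\item[(a)] The map $u\mapsto\Ad(u)\Gamma$ is an injective immersion of $U$. Hence, if $u$ lies in a fixed compact subset of $U$ and $\Ad(u)Y-Y\in\varpi^{-t-O(1)}\Lambda^*$, then $u\in K_{t-O(1)}$.
\item[(b)] By duality, the map $\Fg\to\Fg/\Fg_{\geq-1}$ given by $X\mapsto[X,\Gamma]$ is onto.
\end{itemize}
On $U$ we have $\chi_Y(u)=\chi(a^tua^{-t})$.

Let $A\subset U_0$ be the stabilizer of the character $\chi_Y$ of $K_r$. It contains $K_r\cap U$, and $A\subset K_{t-O(1)}$ by (a). For large $t$ its commutators lie in $K_r\cap\exp\Fg_{\geq4}$, where $\chi_Y$ is trivial. So $A$ acts on $\pi[r,Y]$ by commuting operators, and it has an eigenvector $w\neq0$ there.

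The eigencharacter of $w$ agrees with $\chi_Y$ on $K_r\cap U$. For large $t$, the logarithm identifies $K_{t-O(1)}/K_r$ with an additive quotient of lattices. Hence the eigencharacter is $\chi_Y\chi_Z$ for some $Z\in\varpi^{-r}\Lambda^*$.

By (b) there is $X_0\in\varpi^{t-O(1)}\Lambda$ with $[X_0,Y]\equiv-Z$ modulo $\Fg_{\geq-1}$. Put $k=\exp X_0$ and $w'=\pi(k)w$. For $u=\exp X\in A$ we have
\[
\log(k^{-1}uku^{-1})\in-[X_0,X]+\varpi^{3t-O(1)}\Lambda .
\]
So this commutator lies in $K_r$, and it acts on $w$ by
\[
\psi\big(\kappa([X_0,Y],X)\big)=\chi_Z(u)^{-1}.
\]
Thus $A$ acts on $w'$ by $\chi_Y$. Moreover $w'\in\pi[r,Y']$, where $Y'=\Ad(k)Y$ lies in $Y+\varpi^{-t-O(1)}\Lambda^*$. In particular, $w'$ is fixed by $K_{2t+O(1)}$.

Let $v=\pi(a^t)w'$. By \eqref{fix}, the vector $\pi(a^{-t-j})v$ is fixed by $\exp(\varpi^{2t+j+O(1)}\Lambda_{\leq1})$. So Lemma \ref{shell} applies to the set $U_{t+j+1}\setminus U_{t+j}$ for all $j\geq j_0$, where $j_0\geq0$ is independent of $t$. Consequently $B(v,v)$ is a positive multiple of
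\begin{align}\label{last}
\int_{U_{j_0}}\la\pi(u)w',w'\ra\overline{\chi_Y(u)}\,du .
\end{align}

Suppose that the integrand is non-zero at $u$. By Lemma \ref{orth} and (a), we have $u\in K_{t-O(1)}$. Then $u$ normalizes $K_r$, and so it must fix the character $\chi_{Y'}$ of $K_r$. The element $(\Ad(u)-1)(Y'-Y)$ is bounded independently of $t$, so $u$ also fixes $\chi_Y$. That is, $u\in A$. Therefore \eqref{last} equals $\vol(A)\|w'\|^2>0$, and $\pi_{U,\chi}\neq0$.
\end{proof}

\subsection{An elliptic element of $\Fh^\perp$}
Let $E/F$ be the unramified quadratic extension, and let $\delta\in E^\times$ have trace zero. Put
\[
y=\varpi^{-3},\qquad R(T)=T(T^2-1)(T^2-y^2)(T^2-\varpi),\qquad \mathcal A=F[T]/(R(T)/T).
\]
The algebra $\mathcal A$ is the product of four copies of $F$, where $T=\pm1,\pm y$, and the ramified field $F(\sqrt\varpi)$. Tensoring with $E$ turns each factor into its unramified quadratic extension. So an element of $\mathcal A^\times$ is a norm $\xi\bar\xi$ from $E\otimes\mathcal A$ exactly when it has even valuation in each factor. Here the bar acts on $E$ only.

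Let $\varepsilon\in\mathcal A$ be $\varpi$ in the two factors $T=\pm y$, and $1$ in the others. Let $W$ be the Hermitian plane with Gram matrix $\mathrm{diag}(1,\varpi)$. It is anisotropic and represents every element of $F^\times$. Define
\[
V=W\perp(E\otimes\mathcal A),\qquad
\la\xi,\xi'\ra=\Tr_{E\otimes\mathcal A/E}\Big(\frac{\varepsilon\,\xi\bar\xi'}{R'(T)}\Big)\quad(\xi,\xi'\in E\otimes\mathcal A).
\]
Let $T$ act by zero on $W$ and by multiplication on $E\otimes\mathcal A$. It is self-adjoint, so $\Gamma=\delta T$ lies in $\Fg=\mathfrak u(V)$.

The element $\varepsilon/R'(T)$ is invariant under $T\mapsto-T$. It follows that the planes on which $T^2=1$ and $T^2=y^2$ have determinants of even valuation. The plane on which $T^2=\varpi$, and the plane $W$, have determinants of odd valuation. So the determinant of $V$ is a norm, and $V$ is split.

Let $\theta$ be the identity on $W$ and the automorphism $T\mapsto-T$ on $E\otimes\mathcal A$. It is an isometric involution of trace $2$, and it anticommutes with $\Gamma$. Hence $\kappa(\Gamma,\Fh)=0$, where $\Fh$ is the Lie algebra of its centralizer $H$.

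\begin{lem}\label{Gamma}
The element $\Gamma$ has the following properties.
\begin{itemize}
\item[(1)] It stabilizes no non-zero isotropic subspace of $V$.
\item[(2)] There is no $v\neq0$ with $\la\Gamma^jv,v\ra=0$ for $0\leq j\leq5$.
\item[(3)] There is a triple $\gamma$ of type $[6,1,1]$ with $\Gamma\in f+\Fg_{\geq-1}$.
\end{itemize}
\end{lem}

\begin{proof}
The primary components of $V$ under $T$ are the anisotropic plane $W$ and five non-degenerate subspaces on which $T$ acts irreducibly. This gives (1).

For $v=(w,\xi)\in V$, put
\[
z=\big(\la w,w\ra,\ \varepsilon\xi\bar\xi/R'(T)\big)\in F\times\mathcal A=F[T]/(R).
\]
Then $\la T^jv,v\ra=\Tr(T^jz)$, and $z=0$ only if $v=0$. By Euler's formula, $\Tr(T^j/R'(T))$ equals $0$ for $j\leq5$ and $1$ for $j=6$.

If $v\neq0$ satisfied the equations in (2), we would have $z=\beta/R'(T)$ with $\beta\in F^\times$. Thus $\varepsilon\xi\bar\xi=\beta$. The factor $T=1$ shows that $\beta$ has even valuation, and the factor $T=y$ shows that it has odd valuation. This contradiction proves (2).

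For (3), put $x=\varpi^{-2}$. The element $(T-x)/\varepsilon$ has even valuation in every factor of $\mathcal A$, and $W$ represents $-x/R'(0)$. So there is $v$ with $z=(T-x)/R'(T)$. It satisfies
\[
\la\Gamma^jv,v\ra=0\quad(0\leq j\leq4),\qquad\la\Gamma^5v,v\ra\neq0 .
\]
The vectors $v,\Gamma v,\Gamma^2v$ are then independent, and they span an isotropic subspace.

Choose a semisimple $h\in\Fg$ with eigenvalues $\pm5,\pm3,\pm1,0,0$ on $V$, and let $V^{\geq i}$ be the associated filtration. We may arrange that $V^{\geq5}$, $V^{\geq3}$ and $V^{\geq1}$ are spanned by the first one, two and three of these vectors. Then $\Gamma V^{\geq i}\subset V^{\geq i-2}$ for $i=3,5$. Since $\Gamma$ is skew-adjoint, this gives $\la\Gamma V^{\geq i},V^{\geq j}\ra=0$ whenever $i+j>2$. In other words, $\Gamma\in\Fg_{\geq-2}$.

Let $f$ be the component of $\Gamma$ in $\Fg_{-2}$. It maps the line of weight $i$ onto the line of weight $i-2$ for $i=5,3$ by construction. It does so for $i=1$ because $\la\Gamma^5v,v\ra\neq0$, and for $i=-1,-3$ by adjointness. It kills the plane of weight $0$. So $f$ has type $[6,1,1]$, and $h$ and $f$ belong to an $\mathfrak{sl}_2$-triple.
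\end{proof}

\subsection{The representation}
The varieties of isotropic subspaces and the projective space of $V$ are compact. Hence properties (1) and (2) of Lemma \ref{Gamma} hold for all elements in some neighborhood $\mathcal U$ of $\Gamma$ in $\Fg$.

Take $\gamma$ from Lemma \ref{Gamma}(3), a lattice $\Lambda$ graded for it, and $c$ as in Lemma \ref{packet}. Let $t$ be large, and put
\[
r=t+c,\qquad Y=\varpi^{-2t}\Gamma,\qquad\Pi=\text{c-Ind}_{K_r}^G\chi_Y .
\]
We take $t$ so large that Lemma \ref{packet} applies and $Y+\varpi^{-r}\Lambda^*\subset\varpi^{-2t}\mathcal U$.

Let $\mathfrak n$ be the Lie algebra of a unipotent subgroup, and let $\chi_Z$ be a character of $\exp\mathfrak n$. Suppose that $\Pi_{\exp\mathfrak n,\chi_Z}\neq0$. By Mackey theory, there is $g\in G$ such that $\chi_Y$ and $\chi_{\Ad(g)Z}$ agree on $\exp(\varpi^r\Lambda\cap\Ad(g)\mathfrak n)$. Passing to annihilators, we get
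\begin{align}\label{mackey}
\varpi^{-2t}\mathcal U\cap\Ad(g)(Z+\mathfrak n^\perp)\neq\emptyset .
\end{align}

First take $Z=0$, and let $\mathfrak n$ be the nilradical of a proper parabolic subalgebra. Then \eqref{mackey} contradicts property (1). So all proper Jacquet modules of $\Pi$ vanish. Since $\Pi$ is finitely generated and $G$ has compact center, $\Pi$ is a finite direct sum of irreducible supercuspidal representations \cite{BZ}. Each of them is unitary, and each has a non-zero $\chi_Y$-eigenspace by Frobenius reciprocity.

For large $t$, the logarithm of an element of $K_r\cap H$ lies in $\Fh$. So $\chi_Y$ is trivial on $K_r\cap H$. Therefore $\phi\mapsto\int_H\phi(g)\,dg$ is an $H$-invariant linear form on $\Pi$, and it is non-zero on the function supported on $K_r$. Let $\pi$ be an irreducible summand of $\Pi$ on which this form is non-zero. This gives part (1) of Proposition \ref{P4}. Part (3) follows from Lemma \ref{packet}.

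Finally, let $\gamma_1=(e_1,h_1,f_1)$ be a triple with a Jordan block of size at least $7$, and suppose that $\pi_{\gamma_1}\neq0$. By \eqref{mackey}, after conjugating $\gamma_1$, some $\Gamma_1\in\mathcal U$ has degree at least $-2$ for $\ad\,h_1$. Let $v\neq0$ be an eigenvector of $h_1$ with eigenvalue at least $6$. For $j\leq5$, the vector $\Gamma_1^jv$ involves only eigenvalues at least $-4$. Hence $\la\Gamma_1^jv,v\ra=0$ for $0\leq j\leq5$, which contradicts property (2). This proves part (2) of Proposition \ref{P4}. \qed

\end{document}
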